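\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\AND}{{\normalfont\textsc{and}}}
\newcommand{\OR}{{\normalfont\textsc{or}}}
\newcommand{\NOT}{{\normalfont\textsc{not}}}
\newcommand{\MAJ}{{\normalfont\textsc{maj}}}
\newcommand{\MOD}{{\normalfont\textsc{mod}}}
\newcommand{\Word}{{\normalfont\textsc{Word}}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\TC}{\mathsf{TC}}
\DeclareMathOperator{\pdeg}{pdeg}

\title{Formulas with Modular Gates for Products of Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

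\begin{document}

\maketitle

\begin{abstract}
The word problem $\Word_{S_n,k}$ asks for the $(1,1)$-entry of a product of $k$ permutation matrices of order $n$. Divide and conquer solves it with depth-$(d+1)$ formulas of size $n^{O(dk^{1/d})}$. He and Rossman showed that this is nearly optimal among $S_n^{k-1}$-invariant formulas, even with majority gates, and asked whether the invariance assumption can be dropped.

We drop it for gates that count modulo a prime $p$, at the cost of a factor $\log n$ in the exponent. For all $k\le n$ and all $d$, depth-$(d+1)$ $\{\AND,\OR,\NOT,\MOD_p\}$-formulas for $\Word_{S_n,k}$ have size $2^{\Omega(d(k^{1/d}-1))}$, and circuits have size $2^{\Omega(k^{1/d})}$. The Razborov--Smolensky bounds have $k^{1/2d}$ in place of $k^{1/d}$. In particular, at every fixed depth $d+1$, the logspace-complete problem $\Word_{S_n,n}$ has $\AC^0[p]$ complexity $2^{n^{1/d+o(1)}}$.

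These bounds follow from our main theorem: over every field, the probabilistic degree of $\Word_{S_n,k}$ is $\Theta(k)$ for all $k\le n$. The question for formulas with arbitrarily many majority gates remains open.
\end{abstract}

\section{Introduction}

\subsection{Formulas with modular gates}

Fix a prime $p$. An $\AC[p]$ formula or circuit is built from unbounded fan-in $\AND$, $\OR$ and $\MOD_p$ gates, with negations allowed for free. We write $\mathcal L_{\AC_d[p]}(f)$ and $\mathcal C_{\AC_d[p]}(f)$ for the least size of a depth-$d$ formula and of a depth-$d$ circuit of this kind computing $f$. The classes $\AC$ (only $\AND$ and $\OR$ gates) and $\TC$ ($\MAJ$ gates) have analogous measures.

Without modular gates, the tradeoff between size and depth is well understood for a product of $k$ elements of a fixed group. At depth $d+1$, divide and conquer gives circuits of size exponential in $k^{1/d}$, and this is optimal already for \textsc{Parity} \cite{Hastad,RossmanAS}.

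With modular gates, the lower bounds of Razborov \cite{Razborov} and Smolensky \cite{Smolensky87,Smolensky93} for counting functions of $k$ bits are exponential only in $k^{1/2d}$. Part of this loss is real. Oliveira, Santhanam and Srinivasan \cite{OSS} showed that for fixed $d\ge5$, every symmetric function of $k$ bits has depth-$d$ $\AC[2]$ circuits of size $\exp(\widetilde O(k^{\frac23\cdot\frac1{d-4}}))$. So at large depths parity gates beat divide and conquer, even for products in a cyclic group of order $3$. This paper shows that they give no such speedup for products in large symmetric groups.

\subsection{The word problem over $S_n$}

We encode a $k$-tuple of $n$-by-$n$ permutation matrices by its $kn^2$ entries.

\begin{definition}
The partial Boolean function $\Word_{S_n,k}$ maps a tuple $(M_1,\dots,M_k)$ of permutation matrices to the $(1,1)$-entry of $M_1\cdots M_k$.
\end{definition}

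The family $\{\Word_{S_5,k}\}_k$ is complete for $\mathsf{NC}^1$ \cite{Barrington}, and the family $\{\Word_{S_n,n}\}_n$ is complete for $\mathsf{Logspace}$ \cite{CookMcKenzie}. The word problem is also a special case of pointer chasing and of distance-$k$ connectivity in undirected graphs, so our lower bounds apply to those problems too.

\subsection{The formula size of $\Word_{S_n,k}$}

The value of $\Word_{S_n,k}$ does not change if the columns of $M_i$ and the rows of $M_{i+1}$ are permuted in the same way. This gives an action of $S_n^{k-1}$ on the variables. He and Rossman \cite{HeRossman} studied formulas that are fixed by this action, indicated below by a superscript, and proved
\begin{equation}\label{eq:HR}
  \mathcal L^{S_n^{k-1}}_{\AC_{d+1}}(\Word_{S_n,k})\le kn^{d(k^{1/d}-1)},
  \qquad
  \mathcal L^{S_n^{k-1}}_{\TC_d}(\Word_{S_n,k})\ge n^{d(k^{1/d}-1)}.
\end{equation}
The upper bound assumes that $k^{1/d}$ is an integer, and is $n^{O(dk^{1/d})}$ in general.

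They asked whether the lower bound survives, up to a constant in the exponent, for arbitrary $\TC$ formulas. A positive answer would separate $\mathsf{NC}^1$ from $\mathsf{Logspace}$. It is natural to ask first whether the exponent $d(k^{1/d}-1)$ is correct for non-invariant formulas with a weaker kind of counting gate.

\subsection{Our results}

Our first theorem establishes this exponent for $\MOD_p$ gates. None of our results assumes any symmetry.

\begin{theorem}\label{thm:size}
Fix a prime $p$. For all $n\ge k\ge6$ and $d\ge1$,
\[
  \mathcal L_{\AC_{d+1}[p]}(\Word_{S_n,k})\ge 2^{\Omega(d(k^{1/d}-1))},
  \qquad
  \mathcal C_{\AC_{d+1}[p]}(\Word_{S_n,k})\ge 2^{\Omega(k^{1/d})}.
\]
The implied constants depend only on $p$.
\end{theorem}

The formula bound matches the upper bound in (\ref{eq:HR}), at the same depth, up to a factor $O(\log n)$ in the exponent. For fixed $d$ and $k\le n\le 2^{k^{o(1)}}$, both complexities are therefore $2^{k^{1/d+o(1)}}$.

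Theorem~\ref{thm:size} is a consequence of a statement about polynomials. The \emph{probabilistic degree} $\pdeg^{\FF}(f)$ is the least degree of a random polynomial over the field $\FF$ that agrees with $f$, on each input, with probability at least $3/4$. Symmetric functions of $k$ bits have probabilistic degree $O(\sqrt k)$ \cite{AlmanWilliams}, which is where the exponent $1/2d$ comes from. Our main theorem says that for the word problem with $k\le n$, randomness saves only a constant factor.

\begin{theorem}\label{thm:degree}
For every field $\FF$ and all $n\ge6$ and $k\ge4$,
\[
  \tfrac1{1400}\min\bigl\{k,\sqrt{nk}\bigr\}\ \le\ \pdeg^{\FF}(\Word_{S_n,k})\ \le\ k.
\]
\end{theorem}

The range $k\le n$ reaches a well-known frontier. An input can be written with $N=kn\lceil\log n\rceil$ bits, each of which is a linear function of the matrix entries. So a polynomial improvement of Theorem~\ref{thm:degree} for $k>n$ would give a polynomial-time function of probabilistic degree $N^{1/2+\Omega(1)}$. No such function is known (see \cite{Viola}).

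The lower bound of \cite{HeRossman} treats alternating groups and cyclic groups of prime order alike. Theorem~\ref{thm:degree} separates them. It transfers to $A_{2n}$ through the embedding $M\mapsto M\oplus M$. In contrast, a sum of $k$ residues modulo $n$ is determined by $O(\log n\log k)$ symmetric functions of their binary digits. By \cite{AlmanWilliams}, the word problem for the cyclic group of order $n$ thus has probabilistic degree at most $\sqrt k\,(\log nk)^{O(1)}$.

The symmetry of the function turns Theorem~\ref{thm:degree} into a statement about random permutations.

\begin{corollary}\label{cor:average}
Let $n\ge k\ge6$. For $c\in\{0,1\}$, let $\mathbf M_c$ be a uniformly random input on which $\Word_{S_n,k}$ takes the value $c$. Every polynomial $P$ of degree $D$ over $\FF_p$ satisfies
\[
  \bigl|\Pr[P(\mathbf M_1)=0]-\Pr[P(\mathbf M_0)=0]\bigr|=O(pD/k).
\]
\end{corollary}

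For $p=2$ we can also allow a majority gate of unrestricted fan-in at the output. As in (\ref{eq:HR}), the lower bound then differs from the upper bound by one unit of depth.

\begin{theorem}\label{thm:majority}
Let $n\ge k\ge6$ and $d\ge2$. A depth-$d$ formula for $\Word_{S_n,k}$ that consists of a $\MAJ$ gate applied to $\AC[2]$ formulas has size $2^{\Omega(d(k^{1/d}-1))}$.
\end{theorem}

These results fall short of the question of He and Rossman in two ways. They do not allow majority gates throughout the formula. They also have base $2$ rather than $n$, so they give nothing superpolynomial in $n$ when $k$ grows slowly. The second limitation is inherent in arguments based on degree alone, since $\Word_{S_n,k}$ has degree at most $k$.

\subsection{The lower bound technique}

To each Boolean function $f$ we attach a number $\mu(f)$ that measures how much multiplication by $f$ raises degrees on average. If $\mu(f)$ is a constant fraction of the degree of $f$, then $f$ is far from all polynomials of substantially smaller degree. We bound $\mu(f)$ from below using the down-compression of $f$, which does not depend on the field. Section~\ref{sec:framework} develops this framework.

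The main new step is in Section~\ref{sec:applying}. We find that down-compression turns a product of optional transpositions into the voter model. The voter model on $n$ sites, run on random matchings, takes about $n$ rounds to reach consensus. Every round before that contributes a constant to $\mu$.

\subsection{Related work}

\subsubsection{Non-invariant lower bounds for $\Word_{S_n,k}$}

\begin{itemize}
\item With modular gates, the best previous bounds that we know of come from embedding a counting function in the word problem. At depth $d+1$ this gives circuit size $2^{\Omega(k^{1/2d})}$ \cite{Razborov,Smolensky87,Smolensky93}. For $p=2$ and $n\ge k$, it gives formula size $2^{\Omega(d(k^{1/2d}-1))}$ by Rossman and Srinivasan \cite{RossmanSrinivasan}, and circuit size $2^{\Omega(k^{1/(2d-2)})}$ for fixed $d\ge2$ by \cite{OSS}.

\item Without modular gates, Theorem~\ref{thm:size} follows from the bounds for \textsc{Parity} \cite{Hastad,RossmanAS}. For small $k$ there are also bounds with base $n$, due to Beame, Impagliazzo and Pitassi \cite{BIP} and to Rossman \cite{RossmanFC,Rossman24}. They rely on switching lemmas and do not apply to $\MOD_p$ gates.

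\item If $n$ is exponential in $k$, then every Boolean function of $\Omega(k)$ bits embeds in $\Word_{S_n,k}$, and counting gives probabilistic degree $\Omega(k)$ over $\FF_p$. The resulting size bound is smaller than the number of variables.
\end{itemize}

Matching upper and lower bounds on the exponent for $\AC[2]$ were previously known for approximate counting problems, such as the coin problem \cite{LSSTV,RossmanSrinivasan}.

\subsubsection{Hilbert functions and compression}

Smolensky \cite{Smolensky93} introduced Hilbert functions as a tool for bounding the distance to low-degree polynomials. Our measure $\mu$ adds up this information over all degrees. The monomial basis in Lemma~\ref{lem:compression} is the known lexicographic one \cite{ARS,FRR}; Moran and Rashtchian \cite{MoranRashtchian} relate it to Smolensky's method. Lemma~\ref{lem:formula} is due to Razborov and Smolensky for circuits, and to Rossman and Srinivasan for formulas with $p=2$. We include proofs of both lemmas. Lemma~\ref{lem:smolensky} is a weighted form of the argument in \cite{Smolensky87}.

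Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV} recently gave an explicit function of $N$ bits whose correlation with degree-$D$ polynomials over $\FF_2$ is $2^{-\Omega(N/D^2)}$. Lemma~\ref{lem:xor} is an analogue of their theorem. It gives correlation $2^{-\Omega(k/D)}$ for a function embedded in a word of length $k$.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and $\log$ has base $2$. A permutation matrix $M$ \emph{sends} $a$ to $b$ if $M_{a,b}=1$, so products act from left to right.

\begin{definition}
An \emph{$\AC[p]$ formula} is a rooted tree whose leaves are literals or constants and whose other nodes are $\AND$, $\OR$, $\MOD_p$ or negated $\MOD_p$ gates. A $\MOD_p$ gate outputs $1$ when the sum of its inputs is not divisible by $p$. The \emph{size} of a formula is its number of literal leaves, and its \emph{depth} is the largest number of gates on a branch. \emph{Circuits} are defined in the same way on directed acyclic graphs, and their size is the number of nodes. ``Depth $d$'' always means depth at most $d$.
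\end{definition}

Every formula or circuit for $\Word_{S_n,k}$ with $n\ge2$ has size at least $k$, because it must read an entry of each matrix.

\begin{definition}
Let $f:\Omega\to\{0,1\}$, where $\Omega$ is a subset of a Boolean cube. Then $\pdeg^{\FF}_\varepsilon(f)$ is the least $D$ for which there is a finitely supported random polynomial $\mathbf P$ over $\FF$, of degree at most $D$, with $\Pr[\mathbf P(x)\ne f(x)]\le\varepsilon$ for every $x\in\Omega$. We omit $\varepsilon$ when it is $1/4$, and we omit $\FF$ when it is clear.
\end{definition}

A function $g$ on $\{0,1\}^N$ is a \emph{projection} of $f$ if some substitution of literals and constants maps $\{0,1\}^N$ into $\Omega$ and turns $f$ into $g$. In that case, by averaging, some polynomial of degree at most $\pdeg_\varepsilon(f)$ agrees with $g$ on all but an $\varepsilon$ fraction of $\{0,1\}^N$.

\begin{lemma}\label{lem:error}
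For $0<\varepsilon\le1/2$, we have $\pdeg_\varepsilon(f)\le\lceil5\log(1/\varepsilon)\rceil\pdeg(f)$.
\end{lemma}

\begin{proof}
Substitute $t$ independent copies of $\mathbf P$ into the multilinear polynomial for majority on $t$ bits. If more than half of the arguments of this polynomial are set to the same bit, it becomes that constant, whatever field values the other arguments take. The number $w$ of wrong copies satisfies
\[
  \Pr[w\ge t/2]\le 3^{-t/2}\,\EE[3^w]\le(\sqrt3/2)^t\le2^{-t/5}.\qedhere
\]
\end{proof}

Let $V$ be the algebra of all functions $\{0,1\}^N\to\FF$. The \emph{degree} of a function is that of its multilinear polynomial. Let $V_t$ be the space of functions of degree at most $t$, with $V_{-1}=0$.

Call a basis of $V$ \emph{graded} if every $V_t$ is spanned by the basis elements that it contains. Given graded bases on disjoint sets of variables, their products form a graded basis, and degrees add. Functions of the form ``a nonzero multiple of $u$, plus terms of lower degree'', for distinct elements $u$ of a graded basis, are linearly independent.

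\section{Probabilistic polynomials for $\AC[p]$ formulas}

\begin{lemma}[\cite{Razborov,Smolensky87,RossmanSrinivasan}]\label{lem:formula}
Let $d\ge0$ and $\FF=\FF_p$.
\begin{enumerate}
\item[(a)] If $f$ has a depth-$(d+1)$ $\AC[p]$ formula of size $s\ge1$, then
\[
  \pdeg(f)\le3p\,(48p)^d\Bigl(1+\frac{\log s}{d}\Bigr)^d,
\]
where the last factor is read as $1$ when $d=0$.
\item[(b)] If $f$ has a depth-$(d+1)$ $\AC[p]$ circuit of size $s\ge2$, then $\pdeg(f)\le3p\,(5p\log s)^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $\MOD_p$ gate is computed exactly by $(\sum_iz_i)^{p-1}$. An $\OR$ gate is computed with error at most $2^{-t}$ by
\[
  1-\prod_{j=1}^t\Bigl(1-\bigl(\textstyle\sum_i\mathbf r_{j,i}z_i\bigr)^{p-1}\Bigr),
\]
where the $\mathbf r_{j,i}\in\FF_p$ are independent and uniform. The other gates are obtained by negation. So every gate has a probabilistic polynomial of degree at most $pt$ and error at most $2^{-t}$.

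For (b), take $t=3$ at the output gate and $t=\lceil\log 8s\rceil\le5\log s$ at the other gates, and compose.

For (a), we use induction on $d$. The case $d=0$ has just been shown. Let $d\ge1$, and let the subformulas below the output gate have sizes $s_1,s_2,\dots$. Those of size $0$ are constants. Approximate each of the others with error $s_i/8s$. By Lemma~\ref{lem:error}, this multiplies its degree by at most $16(1+\log(s/s_i))$. Approximate the output gate with $t=3$. The total error is at most $1/4$, and by induction the degree is at most
\[
  3p\,(48p)^d\max_i\,\Bigl(1+\log\frac{s}{s_i}\Bigr)\Bigl(1+\frac{\log s_i}{d-1}\Bigr)^{d-1}.
\]
The expression being maximized is a product of $d$ positive numbers with sum at most $d+\log s$. The AM--GM inequality finishes the proof.
\end{proof}

We will use the following calculation to solve for $s$.

\begin{lemma}\label{lem:solve}
Let $C,d\ge1$ and $s\ge k\ge1$. If $k\le C^d(1+\frac{\log s}d)^d$, then $\log s\ge\frac1{2C}\,d(k^{1/d}-1)$.
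\end{lemma}

\begin{proof}
If $k^{1/d}\ge2C$, then $\log s\ge d(k^{1/d}/C-1)\ge dk^{1/d}/2C$. Otherwise, the inequality $e^x-1\le xe^x$ gives $d(k^{1/d}-1)\le k^{1/d}\ln k\le2C\log s$.
\end{proof}

\section{Overall technique}

Suppose that a polynomial $P$ of degree $D$ approximates $f$. For every function $u$, the product $(f-P)u$ is supported on the inputs where $P$ is wrong. If $\deg(fu)>\deg u+D$, then this product has the same top-degree part as $fu$, whatever $P$ is. So it is enough to find many $u$ whose degree jumps by more than $D$, in such a way that the resulting top-degree parts are independent.

We do not construct these functions. Instead we show that the \emph{sum} of all the jumps is determined by the dimensions of the spaces $fV_t$ and $(1-f)V_t$. These dimensions are bounded below by counting points in the down-compressions of $f$ and $1-f$. No jump exceeds $\deg f$, so a large sum forces many large jumps.

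A step of pointer chasing is a selection: a new bit $y$ chooses between two functions $f_0$ and $f_1$. Down-compression replaces this selection by
\[
  \MAJ(f_0^\flat,\ f_1^\flat,\ \neg y),
\]
where $f_0^\flat$ and $f_1^\flat$ are the compressions of $f_0$ and $f_1$. The step adds to the sum of the jumps in proportion to the probability that $f_0^\flat\ne f_1^\flat$. We are left with a question in probability: for how many rounds can $n$ compressed functions keep disagreeing with one another? The answer is $\Omega(n)$.

\section{The lower bound framework}\label{sec:framework}

In this section $f:\{0,1\}^N\to\{0,1\}$ is arbitrary. We regard it as an element of $V$, so $f^2=f$.

\begin{definition}
Let
\[
  \mu(f)=2^{-N}\sum_{t=0}^{N-1}\bigl(\dim(V_t+fV_t)-\dim V_t\bigr).
\]
\end{definition}

\subsection{Pairs and gaps}

\begin{lemma}\label{lem:basis}
There is a graded basis of $V$ that is partitioned into blocks of two kinds:
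\begin{itemize}
\item \emph{singles} $\{u\}$, where $fu=0$ or $fu=u$;
\item \emph{pairs} $\{u,fu\}$, where $\deg(fu)>\deg u$.
\end{itemize}
\end{lemma}

\begin{proof}
The space $W=fV$ contains two chains of subspaces, $(W\cap V_t)_t$ and $(fV_t)_t$, and $W\cap V_t\subseteq fV_t$. Any two chains of subspaces of a finite-dimensional space have a common adapted basis. That is, there is a basis $w_1,\dots,w_r$ of $W$ such that each member of either chain is spanned by the $w_i$ that it contains.

Let $a_i$ be least such that $w_i\in fV_{a_i}$, so that $a_i\le\deg w_i$. If $a_i=\deg w_i$, put $u_i=w_i$ and form the single $\{w_i\}$. Otherwise choose $u_i\in V_{a_i}$ with $fu_i=w_i$ and form the pair $\{u_i,w_i\}$. In both cases $\deg u_i=a_i$.

We claim that the elements of degree $t$ chosen so far are independent modulo $V_{t-1}$. Suppose that
\[
  \sum_{i:\ a_i=t<\deg w_i}c_iu_i\ +\sum_{j:\ \deg w_j=t}c'_jw_j\ \in\ V_{t-1}.
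\]
The two index sets are disjoint. Multiplying by $f$ gives $\sum c_iw_i+\sum c_j'w_j\in fV_{t-1}$. No $w_i$ in the first sum lies in $fV_{t-1}$, so all $c_i$ vanish. Then $\sum c'_jw_j\in W\cap V_{t-1}$, so all $c_j'$ vanish as well.

Now let $g\in V_t$, and write $fg=\sum_{i:a_i\le t}c_iw_i$. The function $g-\sum_{i:a_i\le t}c_iu_i$ lies in $V_t$ and is annihilated by $f$. Hence the chosen elements of degree $t$ can be completed to a basis of $V_t/V_{t-1}$ using elements annihilated by $f$. Do this for every $t$, and let the new elements be singles.
\end{proof}

We call a basis as in Lemma~\ref{lem:basis} an \emph{$f$-basis}. In a pair $\{u,fu\}$, we call $u$ the \emph{bottom}, $fu$ the \emph{top}, and $\deg(fu)-\deg u$ the \emph{gap}. For a basis element $v$, define
\[
  \chi(v)=\begin{cases}
    \gamma&\text{if $v$ is the top of a pair with gap $\gamma$},\\
    -\gamma&\text{if $v$ is the bottom of a pair with gap $\gamma$},\\
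    0&\text{if $v$ is a single}.
  \end{cases}
\]

\begin{lemma}\label{lem:gaps}
Let $\mathbf v$ be a uniformly random element of an $f$-basis. Then $\chi(\mathbf v)$ is symmetric about $0$, every gap is at most $\deg f$, and $\EE|\chi(\mathbf v)|=2\mu(f)$.
\end{lemma}

\begin{proof}
The first two claims are immediate. The space $V_t+fV_t$ is spanned by the basis elements of degree at most $t$, together with the tops of the pairs whose bottoms have degree at most $t$. So $\dim(V_t+fV_t)-\dim V_t$ counts the pairs with $\deg u\le t<\deg(fu)$. Summing over $t$ shows that the gaps add up to $2^N\mu(f)$. Each gap belongs to two of the $2^N$ basis elements.
\end{proof}

Large gaps rule out low-degree approximations. We state this for several copies of $f$ on disjoint blocks of variables $x^1,\dots,x^m\in\{0,1\}^N$.

\begin{lemma}\label{lem:smolensky}
Let $\zeta\in\FF\setminus\{0,1\}$, and let $G=\zeta^{f(x^1)}\cdots\zeta^{f(x^m)}$. Let $X$ be a sum of $m$ independent copies of $\chi(\mathbf v)$. Then every polynomial $P$ of degree at most $D$ differs from $G$ on at least a $\Pr[X>D]$ fraction of $\{0,1\}^{Nm}$.
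\end{lemma}

\begin{proof}
Note that $\zeta^f=1+(\zeta-1)f$. For an element $v$ of the $f$-basis, define
\[
  v^*=\begin{cases}
    u&\text{if $v=fu$ is the top of the pair $\{u,fu\}$},\\
    v+(\zeta^{-1}-1)fv&\text{if $v$ is a bottom},\\
    v&\text{if $v$ is a single}.
  \end{cases}
\]
In the three cases, $\zeta^fv^*$ equals $(\zeta-1)v+u$, $v$, and one of $v$ and $\zeta v$. So $\zeta^fv^*$ is always a nonzero multiple of $v$ plus terms of lower degree. Also $\deg v^*=\deg v-\chi(v)$.

For an element $U=\prod_iv_i(x^i)$ of the product basis, let $U^*=\prod_iv_i^*(x^i)$ and $\chi(U)=\sum_i\chi(v_i)$. Then $GU^*$ is a nonzero multiple of $U$ plus terms of lower degree. If $\chi(U)>D$, then
\[
  \deg(PU^*)\le D+\deg U-\chi(U)<\deg U,
\]
so $(G-P)U^*$ has the same form. The functions $(G-P)U^*$ with $\chi(U)>D$ are therefore linearly independent. There are $2^{Nm}\Pr[X>D]$ of them, and all are supported on the set where $P\ne G$.
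\end{proof}

\subsection{Compression}

\begin{definition}\label{def:compression}
The \emph{down-compression} $f^\flat:\{0,1\}^N\to\{0,1\}$ is defined by recursion on $N$. If $N=0$, then $f^\flat=f$. Otherwise, let $f_0$ and $f_1$ be obtained by fixing the last variable of $f$ to $0$ and to $1$. For $\alpha\in\{0,1\}^{N-1}$, put
\[
  f^\flat(\alpha,0)=f_0^\flat(\alpha)\vee f_1^\flat(\alpha),
  \qquad
  f^\flat(\alpha,1)=f_0^\flat(\alpha)\wedge f_1^\flat(\alpha).
\]
\end{definition}

By induction, $f$ and $f^\flat$ take the value $1$ equally often. For $\alpha\in\{0,1\}^N$, write $x^\alpha=\prod_jx_j^{\alpha_j}$ and $|\alpha|=\sum_j\alpha_j$.

\begin{lemma}[see \cite{ARS,FRR,MoranRashtchian}]\label{lem:compression}
Over every field, the monomials $x^\alpha$ with $f^\flat(\alpha)=1$ restrict to a basis of the functions on $f^{-1}(1)$.
\end{lemma}

\begin{proof}
The number of these monomials is $|f^{-1}(1)|$, so it suffices to show that they span. Order the multilinear monomials lexicographically, with the last variable least significant. We show by induction on $N$ that whenever $f^\flat(\alpha)=0$, some multilinear polynomial with leading monomial $x^\alpha$ vanishes on $f^{-1}(1)$. Every such monomial can then be rewritten on $f^{-1}(1)$ in terms of smaller ones.

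For $N=0$, the set $f^{-1}(1)$ is empty and we take the polynomial $1$. For $N\ge1$, let $y$ be the last variable and let $\alpha\in\{0,1\}^{N-1}$. When $f_c^\flat(\alpha)=0$, let $g_c$ be a polynomial with leading term $x^\alpha$ that vanishes on $f_c^{-1}(1)$.

If $f^\flat(\alpha,0)=0$, then both $g_0$ and $g_1$ exist. The polynomial $(1-y)g_0+yg_1$ vanishes on $f^{-1}(1)$. Its leading monomial is $x^\alpha$, because the terms $x^\alpha y$ cancel.

If $f^\flat(\alpha,1)=0$, then at least one of $g_0$ and $g_1$ exists. Accordingly, $(y-1)g_0$ or $yg_1$ vanishes on $f^{-1}(1)$ and has leading monomial $x^\alpha y$.
\end{proof}

For a uniformly random $\alpha\in\{0,1\}^N$, define the real number
\[
  \beta(f)=\EE\bigl[f^\flat(\alpha)\,(N/2-|\alpha|)\bigr].
\]

\begin{lemma}\label{lem:beta}
Over every field, $\mu(f)\ge\beta(f)+\beta(1-f)$.
\end{lemma}

\begin{proof}
We have $V_t+fV_t=fV_t\oplus(1-f)V_t$. By Lemma~\ref{lem:compression}, $\dim fV_t\ge\sum_{|\alpha|\le t}f^\flat(\alpha)$, and likewise for $1-f$. Put $\phi(\alpha)=f^\flat(\alpha)+(1-f)^\flat(\alpha)-1$. Then
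\[
  \mu(f)\ \ge\ 2^{-N}\sum_{t=0}^{N-1}\ \sum_{|\alpha|\le t}\phi(\alpha)
  \ =\ \EE\bigl[\phi(\alpha)(N-|\alpha|)\bigr].
\]
Since $\EE[\phi(\alpha)]=0$, we may replace $N$ by $N/2$ in the last expression. Since $\EE[N/2-|\alpha|]=0$, the result is $\beta(f)+\beta(1-f)$.
\end{proof}

\section{Applying the framework}\label{sec:applying}

\subsection{Products of optional transpositions}\label{sec:voter}

Fix an even integer $\ell\ge2$ and perfect matchings $E_1,\dots,E_\ell$ of $[\ell]$. List their $N=\ell^2/2$ edges as $e_1,\dots,e_N$, starting with those of $E_1$, then those of $E_2$, and so on. An edge that occurs in several matchings is listed once for each. Give $e_j$ its own variable $x_j$.

Let $A_i(x)$ be the $\ell$-by-$\ell$ permutation matrix that exchanges the ends of each listed edge $e_j$ of $E_i$ when $x_j=1$, and fixes them when $x_j=0$. Its entries are literals or $0$, and it is its own inverse. For $T\subseteq[\ell]$ with indicator row vector $\mathbf 1_T$, and for $b\in[\ell]$, define
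\[
  f_{T,b}(x)=\bigl(\mathbf 1_T\,A_1(x)\cdots A_\ell(x)\bigr)_b.
\]
This function says whether the point that the product sends to $b$ lies in $T$. It has degree at most $\ell$, and $1-f_{T,b}=f_{[\ell]\setminus T,b}$.

For $\alpha\in\{0,1\}^N$, define sets $Z_0,\dots,Z_N\subseteq[\ell]$ as follows. Let $Z_0=T$. Say that $e_j$ is \emph{split} if exactly one of its ends lies in $Z_{j-1}$, and let
\[
  Z_j=\begin{cases}
    Z_{j-1}\cup e_j&\text{if $e_j$ is split and $\alpha_j=0$},\\
    Z_{j-1}\setminus e_j&\text{if $e_j$ is split and $\alpha_j=1$},\\
    Z_{j-1}&\text{otherwise}.
  \end{cases}
\]
For uniform $\alpha$ this is a voter model \cite{HolleyLiggett}: when two sites disagree, a fair coin decides which opinion they both adopt.

\begin{lemma}\label{lem:voter}
We have $f_{T,b}^\flat(\alpha)=1$ if and only if $b\in Z_N$.
\end{lemma}

\begin{proof}
Apply the optional transpositions to $\mathbf 1_T$ one at a time. Let $g_{j,b}(x_1,\dots,x_j)$ be coordinate $b$ after $j$ of them, so that $g_{N,b}=f_{T,b}$. We show by induction that $g_{j,b}^\flat(\alpha_1,\dots,\alpha_j)$ indicates whether $b\in Z_j$. This is clear for $j=0$.

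If $b\notin e_j$, then both restrictions of $g_{j,b}$ in its last variable equal $g_{j-1,b}$. So $g_{j,b}^\flat$ takes the value of $g_{j-1,b}^\flat$ for either value of $\alpha_j$.

If $e_j=\{b,b'\}$, then the two restrictions are $g_{j-1,b}$ and $g_{j-1,b'}$. So $g_{j,b}^\flat$ equals $g_{j-1,b}^\flat\vee g_{j-1,b'}^\flat$ when $\alpha_j=0$, and $g_{j-1,b}^\flat\wedge g_{j-1,b'}^\flat$ when $\alpha_j=1$. This is the rule defining $Z_j$.
\end{proof}

\begin{lemma}\label{lem:split}
For uniform $\alpha$, the sum $\sum_{b\in[\ell]}\beta(f_{T,b})$ is half the expected number of split edges.
\end{lemma}

\begin{proof}
Let $\xi_j=1-2\alpha_j$, and let $\delta_j$ indicate that $e_j$ is split. The $\xi_j$ are independent uniform signs, and $\delta_j$ depends only on $\xi_1,\dots,\xi_{j-1}$. We have
\[
  |Z_N|=|T|+\sum_j\delta_j\xi_j,
  \qquad
  N/2-|\alpha|=\frac12\sum_i\xi_i.
\]
For $i\ne j$, averaging over $\xi_{\max(i,j)}$ shows that $\EE[\delta_j\xi_j\xi_i]=0$. By Lemma~\ref{lem:voter},
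\[
  \sum_b\beta(f_{T,b})=\EE\bigl[|Z_N|\,(N/2-|\alpha|)\bigr]=\frac12\sum_j\EE[\delta_j].\qedhere
\]
\end{proof}

It remains to choose matchings for which many edges are split. The calculation is the standard one for the decay of disagreement in the voter model.

\begin{theorem}\label{thm:hard}
For every even $\ell\ge2$, there are $E_1,\dots,E_\ell$, $T$ and $b$ such that $h_\ell:=f_{T,b}$ satisfies $\mu(h_\ell)\ge0.15\,\ell$ over every field.
\end{theorem}

\begin{proof}
Fix $T$ of size $\ell/2$. Choose $\alpha$ and the $\ell$ matchings independently and uniformly. Let $z_i=|Z_{i\ell/2}|$ be the size of the set after $i$ matchings, and let $H_i=z_i(\ell-z_i)$. Let $R_i$ be the number of split edges of $E_i$. The edges of $E_i$ are disjoint, so whether one of them is split depends only on $Z_{(i-1)\ell/2}$.

Condition on the first $i-1$ matchings and their coins. Exactly $H_{i-1}$ pairs of points have one end in $Z_{(i-1)\ell/2}$, and each belongs to $E_i$ with probability $1/(\ell-1)$. Hence
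\[
  \EE[R_i]=\frac{\EE[H_{i-1}]}{\ell-1}.
\]
If we condition on $E_i$ as well, then $z_i-z_{i-1}$ is a sum of $R_i$ independent uniform signs. It has mean $0$ and variance $R_i$, so
\[
  \EE[H_i]=\EE[H_{i-1}]-\EE[R_i]=\Bigl(1-\frac1{\ell-1}\Bigr)\EE[H_{i-1}].
\]
Since $H_0=\ell^2/4$, the expected total number of split edges is
\[
  H_0-\EE[H_\ell]
  =\frac{\ell^2}4\Bigl(1-\Bigl(1-\frac1{\ell-1}\Bigr)^{\ell}\Bigr)
  \ge\frac{\ell^2}4\Bigl(1-\frac1e\Bigr)\ge0.15\,\ell^2.
\]

The same holds with $[\ell]\setminus T$ in place of $T$. By Lemma~\ref{lem:split}, the average over the matchings of $\sum_b\bigl(\beta(f_{T,b})+\beta(1-f_{T,b})\bigr)$ is at least $0.15\,\ell^2$. So for some matchings and some $b$, the summand is at least $0.15\,\ell$. Now apply Lemma~\ref{lem:beta}.
\end{proof}

\subsection{Embedding in the word problem}

The function $h_\ell$ is a sum of several entries of a product. To express it by a single entry, we run the product backward, record the answer in a counter, and run the product forward again.

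\begin{lemma}\label{lem:embed}
Let $q\ge2$, $m\ge1$, $n\ge q\ell$ and $k\ge2\ell m$. For every $c\in\ZZ_q$, the indicator $g_c$ of the condition
\[
  h_\ell(x^1)+\dots+h_\ell(x^m)\equiv c\pmod q
\]
is a projection of $\Word_{S_n,k}$.
\end{lemma}

\begin{proof}
We use permutations of $[\ell]\times\ZZ_q$, with each $A_i(x)$ acting on the first coordinate. Let $K$ be the fixed permutation that adds $1$ to the second coordinate exactly when the first lies in $T$. The product
\[
  A_\ell(x)\cdots A_1(x)\,K\,A_1(x)\cdots A_\ell(x)
\]
sends $(b,r)$ to $(b,r+h_\ell(x))$. Concatenate these products for $x=x^1,\dots,x^m$, and finish by subtracting $c$ from the second coordinate. The result fixes $(b,0)$ exactly when $g_c=1$.

Absorb each constant permutation into a neighboring factor. This leaves $2\ell m$ permutation matrices whose entries are literals or constants. Rename $(b,0)$ as $1$, and pad with fixed points and identity matrices.
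\end{proof}

\subsection{Proof of Theorem~\ref{thm:degree}}

The upper bound holds because an entry of a product of $k$ matrices is a polynomial of degree $k$ in their entries.

For the lower bound, let $\ell$ be the largest even integer that is at most $\min\{n/3,k/2\}$, and let $m=\lfloor k/2\ell\rfloor$. Then $\ell\ge2$, $m\ge1$, $\ell\ge\min\{n,k\}/6$ and $m\ge k/4\ell$. So
\begin{equation}\label{eq:parameters}
  \ell\sqrt m\ \ge\ \tfrac12\sqrt{k\ell}\ \ge\ \tfrac15\min\bigl\{k,\sqrt{nk}\bigr\}.
\end{equation}
Choose $q\in\{2,3\}$ different from the characteristic of $\FF$. Enlarging the field cannot increase the probabilistic degree, so we may assume that $\FF$ contains a primitive $q$th root of unity $\zeta$.

Let $D=\pdeg_{1/256}(\Word_{S_n,k})$. By Lemma~\ref{lem:embed}, each $g_c$ agrees with a polynomial of degree at most $D$ on all but a $1/256$ fraction of its inputs. Hence
\[
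  G=\prod_{i=1}^m\zeta^{h_\ell(x^i)}=\sum_{c\in\ZZ_q}\zeta^cg_c
\]
agrees with such a polynomial on all but a $3/256$ fraction. Let $X=X_1+\dots+X_m$ be the random variable of Lemma~\ref{lem:smolensky} for $f=h_\ell$. That lemma gives
\begin{equation}\label{eq:tail}
  \Pr[X>D]\le3/256.
\end{equation}

Let $\sigma^2=\EE[X_i^2]$. By Lemma~\ref{lem:gaps} and Theorem~\ref{thm:hard}, the $X_i$ are symmetric, $|X_i|\le\ell$, and $\sigma\ge\EE|X_i|\ge0.3\,\ell$. Thus $\EE[X_i^4]\le\ell^2\sigma^2\le12\sigma^4$, and
\[
  \EE[X^2]=m\sigma^2,\qquad
  \EE[X^4]\le12m\sigma^4+3m(m-1)\sigma^4\le12m^2\sigma^4.
\]
The Paley--Zygmund inequality gives $\Pr[X^2>m\sigma^2/4]\ge\frac9{16}\cdot\frac1{12}=\frac3{64}$. By symmetry,
\[
  \Pr[X>\sigma\sqrt m/2]\ge3/128.
\]
Comparing with (\ref{eq:tail}), we get $D>\sigma\sqrt m/2\ge0.15\,\ell\sqrt m$. Finally, Lemma~\ref{lem:error} and (\ref{eq:parameters}) give
\[
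  \pdeg(\Word_{S_n,k})\ \ge\ \frac D{40}\ \ge\ \frac1{1400}\min\bigl\{k,\sqrt{nk}\bigr\}.
\]
This completes the proof.\qed

\subsection{Proofs of Theorem~\ref{thm:size} and Corollary~\ref{cor:average}}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Since $k\le n$, Theorem~\ref{thm:degree} gives $\pdeg^{\FF_p}(\Word_{S_n,k})\ge k/1400$.

For a depth-$(d+1)$ formula of size $s$, Lemma~\ref{lem:formula}(a) now gives $k\le C^d(1+\frac{\log s}d)^d$ with $C=4200\cdot48p^2$. As $s\ge k$, Lemma~\ref{lem:solve} gives the formula bound.

For a depth-$(d+1)$ circuit of size $s$, Lemma~\ref{lem:formula}(b) gives $k\le4200p\,(5p\log s)^d$. So $\log s\ge k^{1/d}/(21000p^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:average}]
Let $\Gamma$ be the group of tuples $(\pi_0,\dots,\pi_k)$ of permutation matrices in which $\pi_0$ and $\pi_k$ fix the point $1$. It acts on inputs by $M_i\mapsto\pi_{i-1}M_i\pi_i^{-1}$, and this action permutes the variables. Every input lies in the same orbit as $(M_1\cdots M_k,I,\dots,I)$. The stabilizer of $1$ has exactly two double cosets in $S_n$. So the orbits of $\Gamma$ are the two level sets of $\Word_{S_n,k}$.

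Let $\delta$ be the difference in the statement, and assume that $\delta>0$. Take $t=\lceil8/\delta^2\rceil$ independent uniform elements $\gamma_1,\dots,\gamma_t$ of $\Gamma$. For each input $M$, the values $P(\gamma_jM)^{p-1}$ are independent bits. Their common mean takes one of two values at distance $\delta$, according to $\Word_{S_n,k}(M)$. By Chebyshev's inequality, a fixed threshold function of these bits, or its negation, equals $\Word_{S_n,k}(M)$ with probability at least $7/8$.

Alman and Williams \cite{AlmanWilliams} proved that, over every field, each symmetric function $g$ of $t$ bits has $\pdeg_\varepsilon(g)=O(\sqrt{t\log(1/\varepsilon)})$. Taking $\varepsilon=1/8$ and composing gives $\pdeg(\Word_{S_n,k})=O(pD/\delta)$. Theorem~\ref{thm:degree} then gives $\delta=O(pD/k)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:majority}}

In this section $\FF=\FF_2$. To handle a majority gate we need an exponentially small bound on correlation. We obtain it for the parity of several copies of $h_\ell$.

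\subsection{A correlation bound}

\begin{lemma}\label{lem:xor}
Let $g=h_\ell(x^1)+\dots+h_\ell(x^m)$ over $\FF_2$. Every polynomial $P$ of degree at most $\ell/10$ satisfies
\[
  \bigl|\EE\,(-1)^{g+P}\bigr|\le(4/5)^m,
\]
where the expectation is over uniform inputs.
\end{lemma}

\begin{proof}
Fix an $h_\ell$-basis, and call a pair \emph{long} if its gap exceeds $\ell/10$. Let $\rho$ be the fraction of basis elements that lie in long pairs. Lemma~\ref{lem:gaps} and Theorem~\ref{thm:hard} give $0.3\,\ell\le\ell/10+\rho\ell$, so $\rho\ge1/5$.

Partition the product basis into \emph{cells} $B_1\times\dots\times B_m$, where each $B_i$ is a single or a pair. Call a cell \emph{good} if some $B_i$ is long. Good cells contain at least a $1-(4/5)^m$ fraction of the product basis.

In each good cell, fix an index $j$ for which $B_j$ has the largest gap. Call an element $U$ of the cell \emph{low} if its $j$th factor is the bottom of $B_j$, and \emph{high} otherwise. The map $U\mapsto U^+=h_\ell(x^j)U$ is a bijection from the low elements of the cell to its high elements.

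Let $U$ be low, and expand $(g+P)U$ in the product basis. The term $PU$ has degree less than $\deg U^+$. For $i\ne j$, the term $h_\ell(x^i)U$ is either $0$ or a low element of the same cell, and by the choice of $j$ its degree is at most $\deg U^+$. So $U^+$ occurs with coefficient $1$, and every other high element that occurs, from any cell, has smaller degree.

It follows that the functions $(g+P)U$, over all low $U$ in all good cells, are linearly independent. They are supported on the set where $g\ne P$. Therefore
\[
  \Pr[g\ne P]\ge\tfrac12\bigl(1-(4/5)^m\bigr).
\]
Applying this to both $P$ and $P+1$ proves the lemma.
\end{proof}

\subsection{Removing the output gate}

Let $\Phi=\MAJ(\Phi_1,\Phi_2,\dots)$ have depth $d$ and size $s\ge k$, and suppose that it computes $\Word_{S_n,k}$. By Lemma~\ref{lem:formula}(a), each $\Phi_i$ computes a function of probabilistic degree at most
\[
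  B=6\cdot96^{d-2}\Bigl(1+\frac{\log s}{d-2}\Bigr)^{d-2}.
\]
We claim that
\begin{equation}\label{eq:majority}
  k=O(B\log^2s).
\end{equation}

Let $m=\lceil4\log(8s)\rceil$, so that $\eta:=(4/5)^m\le1/8s$. If $k<4m$, then (\ref{eq:majority}) is immediate. Otherwise let $\ell$ be the largest even integer that is at most $k/2m$. Then $\ell\ge2$, $\ell\ge k/4m$ and $n\ge2\ell$. By Lemma~\ref{lem:embed} with $q=2$ and $c=1$, some substitution turns $\Phi$ into a formula for the function $g$ of Lemma~\ref{lem:xor}. Let $\phi_i$ be the function that $\Phi_i$ computes after this substitution.

We now use the discriminator argument of Hajnal et al.\ \cite{HMPST}. The integer $\sum_i\phi_i$ is larger on every input with $g=1$ than on every input with $g=0$. At most $s$ of the $\phi_i$ are nonconstant. So for some $i$,
\[
  \Pr[\phi_i=1\mid g=1]-\Pr[\phi_i=1\mid g=0]\ge1/s.
\]
Lemma~\ref{lem:xor} with $P=0$ gives $|\EE(-1)^g|\le\eta$. The covariance of $(-1)^{\phi_i}$ and $(-1)^g$ is thus at least
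\[
  \frac{4\Pr[g=0]\Pr[g=1]}s\ \ge\ \frac{1-\eta^2}s,
\]
and so
\[
  \EE\,(-1)^{g+\phi_i}\ \ge\ \frac{1-\eta^2}s-\eta\ >\ \frac3{4s}.
\]

By Lemma~\ref{lem:error}, some polynomial $P$ of degree at most $\lceil5\log(4s)\rceil B$ differs from $\phi_i$ on at most a $1/4s$ fraction of inputs. Then $\EE(-1)^{g+P}>1/4s>\eta$. By Lemma~\ref{lem:xor}, $\deg P>\ell/10\ge k/40m$. This proves (\ref{eq:majority}).

By the AM--GM inequality,
\[
  (\log s)^2\Bigl(1+\frac{\log s}{d-2}\Bigr)^{d-2}\le\Bigl(1+\frac{3\log s}d\Bigr)^d.
\]
So (\ref{eq:majority}) gives $k\le C^d(1+\frac{\log s}d)^d$ for an absolute constant $C$. Lemma~\ref{lem:solve} completes the proof.\qed

\section{Future directions}

Theorem~\ref{thm:size} leaves a factor of $\log n$ in the exponent. Recovering it requires a method that can distinguish between functions of the same degree. Even the following is open.

\begin{question}
Fix $p$ and $d$. Is $\mathcal C_{\AC_d[p]}(\Word_{S_n,k})$ superpolynomial in $n$ whenever $k\to\infty$, however slowly?
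\end{question}

For fixed $n$, Theorem~\ref{thm:degree} gives only $\Omega(\sqrt k)$. A positive answer to the next question would improve the Razborov--Smolensky bound as a function of the input length.

\begin{question}
Is $\pdeg^{\FF_p}(\Word_{S_5,k})=\Omega(k)$?
\end{question}

Finally, the question of He and Rossman remains open for $\TC$ formulas, even with base $2$.

\begin{question}
Is $\mathcal L_{\TC_d}(\Word_{S_n,n})\ge2^{\Omega(d(n^{1/d}-1))}$?
\end{question}

\end{document}
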